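\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\newcommand{\ZFC}{\textsf{ZFC}}
\newcommand{\CH}{\textsf{CH}}
\newcommand{\GCH}{\textsf{GCH}}
\newcommand{\MA}{\textsf{MA}}
\newcommand{\PFA}{\textsf{PFA}}
\newcommand{\ahead}{\trianglelefteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{No arrow ultrafilters on $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in $\ZFC$ that no uniform ultrafilter $U$ on $\omega_1$ satisfies $U\to(U,3)^2$. This removes the assumption on cardinal arithmetic from a theorem of Hajnal, and it shows that the existence of a uniform ultrafilter with this property on some uncountable set is equiconsistent with a measurable cardinal. The main step is the construction of a triangle-free graph on the finite subsets of $\omega_1$ with no cofinal independent set. We also show that this construction has no counterpart for order types: $\PFA$ implies $\omega_1^\omega\to(\omega_1^\omega,3)^2$, the uncountable analogue of Chang's theorem on $\omega^\omega$.
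\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Dushnik and Miller, every triangle-free graph on an infinite cardinal $\kappa$ has an independent set of size $\kappa$. It is natural to ask whether all these independent sets can be found in a single ultrafilter. Ultrafilters of this kind were studied by Baumgartner and Taylor in \cite{BT}.

\begin{definition}
Let $U$ be an ultrafilter on a set $I$. We write $U\to(U,3)^2$, and say that $U$ is \emph{$3$-arrow}, if every triangle-free graph on $I$ has an independent set in $U$.
\end{definition}

Selective ultrafilters on $\omega$ are $3$-arrow, and so are normal measures on measurable cardinals. Kanamori and Taylor \cite{KT} proved from $\GCH$ that no uniform ultrafilter on a successor cardinal is $3$-arrow; the case of $\omega_1$ is an older result of Hajnal (see \cite{KT}). This leaves the question whether $\omega_1$ can carry a uniform $3$-arrow ultrafilter when the continuum is large.

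There is some evidence that it might. Under $\CH$ we have the negative ordinal relations $\omega_1\cdot\omega\not\to(\omega_1\cdot\omega,3)^2$ and $\omega_1^2\not\to(\omega_1^2,3)^2$ (\cite{EH}, \cite{Hajnal}; see \cite{Larson} and \cite{CGW} for weaker hypotheses).\footnote{For an ordinal $\alpha$, the relation $\alpha\to(\alpha,3)^2$ says that every triangle-free graph on $\alpha$ has an independent set of order type $\alpha$. Such an $\alpha$ is called a \emph{partition ordinal}. Products and powers of ordinals are taken in the ordinal sense.} However, Baumgartner \cite{Baumgartner} showed that $\MA_{\aleph_1}$ implies $\omega_1\cdot\omega\to(\omega_1\cdot\omega,3)^2$. Moreover, the Proper Forcing Axiom ($\PFA$) provides an ultrafilter which is Rudin--Keisler minimal among the uniform ultrafilters on $\omega_1$ (\cite{BMS}).

Our main theorem answers the question negatively.

\begin{theorem}\label{main}
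No uniform ultrafilter on $\omega_1$ is $3$-arrow.
\end{theorem}

The principal case is that of a regular ultrafilter, and it is settled by the following result. Here $X\subseteq[\omega_1]^{<\omega}$ is \emph{cofinal} if every finite subset of $\omega_1$ is included in a member of $X$.

\begin{theorem}\label{cofinal}
There is a triangle-free graph on $[\omega_1]^{<\omega}$ with no cofinal independent set.
\end{theorem}

This should be compared with the theorem of Jech and Shelah \cite{JS} that every finite colouring of the pairs $v\subsetneq w$ in $[\omega_1]^{<\omega}$ has a cofinal homogeneous set. The edges of our graph will join incomparable sets.

Let us sketch the idea. We define a kind of directed distance between finite sets of countable ordinals by counting the oscillations between the ladders of their members.\footnote{The use of oscillations to produce negative partition relations is due to Todor\v{c}evi\'c (see \cite{PPT}).} We then join $v$ to a larger set $w$ when their distance is $(|w|-|v|)^2$. The triangle inequality rules out triangles. Now, a cofinal family contains many pairs $v'\subsetneq w$, and we may take for $v$ an isomorphic copy of $v'$ which oscillates with $v'$ as often as we like. The difficulty is that $w$ has other points, over which we have no control, and these could bring $w$ closer to $v$ than intended. We deal with this by labelling the ordinals with reals and comparing two ladders only when their labels agree for long enough. The length of agreement is chosen so that the triangle inequality survives.

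Ordered first by size and then lexicographically, $[\omega_1]^{<\omega}$ has order type $\omega_1^\omega$. One might therefore hope to turn Theorem \ref{cofinal} into a negative relation for this ordinal. Our last theorem shows that this is not possible.

\begin{theorem}\label{ordinal}
$(\PFA)$ $\omega_1^\omega\to(\omega_1^\omega,3)^2$.
\end{theorem}

Theorem \ref{ordinal} is the analogue, one cardinal up, of Chang's theorem $\omega^\omega\to(\omega^\omega,3)^2$ (\cite{Chang}). Baumgartner's examples in \cite{Baumgartner} are $\omega_1\cdot\omega$ and $\omega_1\cdot\omega^2$ and, as far as we know, no ordinal between $\omega_1^2$ and $\omega_2$ had been shown to be consistently a partition ordinal. Some hypothesis is needed. Indeed, mapping each summand of $\omega_1^\omega=\sum_{n\geq1}\omega_1^n$ bijectively onto a copy of $\omega_1$ sends sets of type $\omega_1^\omega$ to sets of type $\omega_1\cdot\omega$, and so the relation fails under $\CH$ by \cite{EH}.

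\subsection{Some consequences for larger cardinals}

Given an ultrafilter $U$ on $I$ and a function $f:I\to J$, let $f_*U=\{Y\subseteq J\,:\,f^{-1}[Y]\in U\}$.

\begin{fact}\label{image}
If $U$ is $3$-arrow, then so is $f_*U$.
\end{fact}

\begin{proof}
Given a triangle-free graph on $J$, join $x$, $y\in I$ when $f(x)$ and $f(y)$ are joined. This graph is triangle-free, and if $X\in U$ is independent in it, then $f[X]\in f_*U$ is independent in the given graph.
\end{proof}

Recall that $U$ is \emph{$(\omega,\lambda)$-regular} if there are sets $A_\alpha\in U$, for $\alpha<\lambda$, such that each point belongs to $A_\alpha$ for only finitely many $\alpha$.

\begin{corollary}\label{regular}
No $(\omega,\omega_1)$-regular ultrafilter is $3$-arrow.
\end{corollary}

\begin{proof}
Let $f(x)=\{\alpha<\omega_1\,:\,x\in A_\alpha\}$. Every member of $f_*U$ is cofinal in $[\omega_1]^{<\omega}$. Now apply Theorem \ref{cofinal} and Fact \ref{image}.
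\end{proof}

\begin{corollary}
The existence of a uniform $3$-arrow ultrafilter on an uncountable cardinal is equiconsistent with the existence of a measurable cardinal.
\end{corollary}

\begin{proof}
One direction is given by normal measures. For the other, Donder \cite{Donder} proved that if there is no inner model with a measurable cardinal, then every uniform ultrafilter on a cardinal $\kappa$ is $(\omega,\lambda)$-regular for all $\lambda<\kappa$. So Corollary \ref{regular} applies when $\kappa>\omega_1$, and Theorem \ref{main} when $\kappa=\omega_1$.
\end{proof}

Our notation is that of \cite{Jech}. For sets of ordinals, $b<c$ means that every member of $b$ is below every member of $c$. In Section \ref{construction} we define two graphs and check that they have no triangles. In Section \ref{proof} we show that their independent sets are small and deduce Theorems \ref{cofinal} and \ref{main}. Section \ref{types}, which can be read on its own, contains the proof of Theorem \ref{ordinal}.

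\section{The main construction}\label{construction}

Let $\Lambda$ be the set of nonzero countable limit ordinals. For each $\delta\in\Lambda$ we fix a cofinal set $C_\delta\subseteq\delta\setminus\{0\}$ of order type $\omega$, with increasing enumeration $(\delta(i))_{i<\omega}$. We also fix pairwise distinct $r_\delta\in2^\omega$, for $\delta\in\Lambda$.

Given $\gamma$, $\delta\in\Lambda$, we write $\gamma\ahead\delta$ if $\gamma(i)\leq\delta(i)$ for all $i<\omega$. In that case we let
$$\osc(\gamma,\delta)=|\{i<\omega\,:\,\gamma(i)<\delta(i)<\gamma(i+1)\}|.$$
This number is $0$ if $\gamma=\delta$, and it is finite if $\gamma<\delta$.

For $\eta<\omega_1$, let $k(\delta,\eta)=|C_\delta\cap\eta|\leq\omega$. We write $\gamma\ahead_\eta\delta$ if
\begin{itemize}
\item $\gamma\ahead\delta$, and
\item $r_\gamma\restriction k(\delta,\eta)=r_\delta\restriction k(\delta,\eta)$.
\end{itemize}

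\begin{fact}\label{compose}
Suppose $\eta\leq\eta'$, $\gamma\ahead_\eta\beta$, and $\beta\ahead_{\eta'}\delta$. Then $\gamma\ahead_\eta\delta$ and
$$\osc(\gamma,\delta)\leq\osc(\gamma,\beta)+\osc(\beta,\delta).$$
\end{fact}

\begin{proof}
Clearly $\gamma\ahead\delta$. We have $k(\delta,\eta)\leq k(\delta,\eta')$, and also $k(\delta,\eta)\leq k(\beta,\eta)$ because $\beta\ahead\delta$. Hence $r_\gamma$, $r_\beta$ and $r_\delta$ agree below $k(\delta,\eta)$.

Suppose $i$ is counted in $\osc(\gamma,\delta)$. Then
$$\gamma(i)\leq\beta(i)\leq\delta(i)<\gamma(i+1)\leq\beta(i+1).$$
If $\beta(i)<\delta(i)$, then $i$ is counted in $\osc(\beta,\delta)$. Otherwise $\gamma(i)<\delta(i)=\beta(i)$, and $i$ is counted in $\osc(\gamma,\beta)$.
\end{proof}

Given nonempty finite $v$, $w\subseteq\Lambda$, we let
$$\dist(v,w)=\max_{\delta\in v}\ \min\{\osc(\gamma,\delta)\,:\,\gamma\in w,\ \gamma\ahead_{\max w}\delta\},$$
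where $\min\emptyset=\infty$.

\begin{definition}
$\mathcal G$ is the graph on $[\Lambda]^{<\omega}$ whose edges are the pairs $\{v,w\}$ of nonempty sets such that
\begin{enumerate}
\item $|v|<|w|$,
\item $\max w<\max v$, and
\item $\dist(v,w)=(|w|-|v|)^2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{G-free}
$\mathcal G$ is triangle-free.
\end{lemma}

\begin{proof}
Suppose $\{v,w,u\}$ is a triangle, where $|v|<|w|<|u|$, and let $a=|w|-|v|$ and $b=|u|-|w|$. Note that $\max u<\max w$.

Given $\delta\in v$, there is some $\beta\in w$ with $\beta\ahead_{\max w}\delta$ and $\osc(\beta,\delta)\leq a^2$. There is then some $\gamma\in u$ with $\gamma\ahead_{\max u}\beta$ and $\osc(\gamma,\beta)\leq b^2$. By Fact \ref{compose}, $\gamma\ahead_{\max u}\delta$ and $\osc(\gamma,\delta)\leq a^2+b^2$. Thus $(a+b)^2=\dist(v,u)\leq a^2+b^2$, which is absurd.
\end{proof}

We will need a second graph for the ultrafilters extending the club filter. It depends on a function $h:\Lambda\to\omega$, which we use to delay the ladders. For $\delta\in\Lambda$ and $i<\omega$, let
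$$\delta\la i\ra=\begin{cases}0&\text{if }i<h(\delta),\\ \delta(i-h(\delta))&\text{otherwise.}\end{cases}$$
Let $\len(\gamma,\delta)$ be the supremum of those $q<\omega$ for which there are $i_0,\ldots,i_q<\omega$ such that $\delta\la i_s\ra<\gamma\la i_{s+1}\ra$ for all $s<q$.

\begin{definition}
$\mathcal H_h$ is the graph on $\Lambda$ in which $\gamma<\delta$ are joined if and only if
\begin{enumerate}
\item $h(\gamma)>h(\delta)$,
\item $\gamma\la i\ra\leq\delta\la i\ra$ for all $i<\omega$, and
\item $\len(\gamma,\delta)=h(\gamma)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{H-free}
$\mathcal H_h$ is triangle-free.
\end{lemma}

\begin{proof}
Suppose $\gamma<\beta<\delta$ form a triangle. Since $\gamma\la i\ra\leq\beta\la i\ra$ for all $i$, we have $\len(\gamma,\delta)\leq\len(\beta,\delta)$. This says that $h(\gamma)\leq h(\beta)$, contradicting (1).
\end{proof}

\section{Proving Theorems \ref{main} and \ref{cofinal}}\label{proof}

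\subsection{Interleaving}
In both graphs, edges will be found by reflecting a configuration whose parts are separated by elementary submodels. We isolate the reflection argument first.

Let $p<\omega$, and let $\mathcal B$ be a set of $(p+1)$-tuples of nonempty finite subsets of $\omega_1$. We define the \emph{extendible} sequences by downward recursion on their length. Those of length $p+1$ are the members of $\mathcal B$. A sequence $\vec b$ of length at most $p$ is extendible if for every $\alpha<\omega_1$ there is some $b$ such that $\min b>\alpha$ and $\vec b^{\,\frown}(b)$ is extendible. We say that $\mathcal B$ is \emph{spread} if the empty sequence is extendible.

Thus, a member of a spread set can be chosen one coordinate at a time, with each coordinate as high as we please.

\begin{lemma}\label{spread}
Let $M_0\in\ldots\in M_p$ be countable elementary submodels of $H(\omega_2)$ with $\mathcal B\in M_0$, and let $\delta_j=M_j\cap\omega_1$. Suppose there is some $(b_1,\ldots,b_{p+1})\in\mathcal B$ such that $b_j\subseteq[\delta_{j-1},\delta_j)$ for $1\leq j\leq p$ and $\min b_{p+1}\geq\delta_p$. Then $\mathcal B$ is spread.
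\end{lemma}

\begin{proof}
We show by downward induction on $j\leq p+1$ that $(b_1,\ldots,b_j)$ is extendible. Let $j\leq p$. Both this sequence and the set of extendible sequences belong to $M_j$. So if it were not extendible, some $\alpha<\delta_j$ would witness this. But $\min b_{j+1}\geq\delta_j$, and $(b_1,\ldots,b_{j+1})$ is extendible.
\end{proof}

\subsection{Cofinal sets}

Since $|\Lambda|=\aleph_1$, the next lemma and Lemma \ref{G-free} together prove Theorem \ref{cofinal}.

\begin{lemma}\label{G-edge}
Every cofinal $X\subseteq[\Lambda]^{<\omega}$ contains an edge of $\mathcal G$.
\end{lemma}

\begin{proof}
Let $M_0\in M_1\in\ldots$ be an $\omega$-chain of countable elementary submodels of $H(\omega_2)$ containing $X$ and the sequences of ladders and reals. Let $\delta_j=M_j\cap\omega_1$ and $\delta=\sup_j\delta_j$. Pick $v^*$, $w^*\in X$ such that $\delta\in v^*\subsetneq w^*$, and let $p=(|w^*|-|v^*|)^2$.

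Let us write $k_j=|C_\delta\cap\delta_j|$. By passing to a subsequence of the models, we may assume the following.
\begin{itemize}
\item $w^*\cap\delta\subseteq\delta_0$, and $C_\varepsilon\cap\delta\subseteq\delta_0$ for every $\varepsilon\in w^*$ above $\delta$.
\item The sequences $r_\varepsilon\restriction k_0$, for $\varepsilon\in w^*$, are pairwise distinct.
\item $k_0<k_1<\ldots$
\end{itemize}
For $\varepsilon\in w^*$ above $\delta$, let $l_\varepsilon=|C_\varepsilon\cap\delta|$. Fix $K<\omega$ above $k_p$ and all the $l_\varepsilon$.

Let us call $t=(v_t,w_t)\in X\times X$ a \emph{copy} if there is an order isomorphism $\pi_t:w^*\to w_t$ such that
\begin{enumerate}
\item $\pi_t[v^*]=v_t$, and $\pi_t$ is the identity on $w^*\cap\delta$;
\item $r_{\pi_t(\varepsilon)}\restriction K=r_\varepsilon\restriction K$ for all $\varepsilon\in w^*$;
\item $C_\varepsilon\cap\delta_0$ is an initial segment of $C_{\pi_t(\varepsilon)}$ for all $\varepsilon\in w^*\setminus\delta$.
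\end{enumerate}
We write $\varepsilon^t$ for $\pi_t(\varepsilon)$. Given a copy $t$, let
\begin{align*}
b_j(t)&=\{\delta^t(i)\,:\,k_{j-1}\leq i<k_j\}\qquad(1\leq j\leq p),\\
b_{p+1}(t)&=\{\delta^t(k_p)\}\cup\{\varepsilon^t(l_\varepsilon)\,:\,\varepsilon\in w^*,\ \varepsilon>\delta\}.
\end{align*}
If we refer to the members of $w^*$ by their positions, then these definitions use only parameters from $M_0$. Hence the set $\mathcal B$ of all tuples $(b_1(t),\ldots,b_{p+1}(t))$ is in $M_0$. It is spread, by Lemma \ref{spread} applied to the tuple coming from the copy $(v^*,w^*)$.

We now build two members of $\mathcal B$, choosing their coordinates alternately. Once the first of them is complete we fix a copy $t$ giving rise to it, and we let $\eta=\max w_t$. We then choose the last coordinate of the second one above $\eta$. In this way we obtain copies $t$ and $t'$ such that
$$b_1(t)<b_1(t')<\ldots<b_p(t)<b_p(t')<b_{p+1}(t)<\{\eta\}<b_{p+1}(t').$$
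Let $w=w_t$ and $v=v_{t'}$. Then $|v|<|w|$, $(|w|-|v|)^2=p$, and $\max v\geq\delta^{t'}>\eta=\max w$. It remains to see that $\dist(v,w)=p$. We compute the minimum associated with $\varepsilon^{t'}$ for each $\varepsilon\in v^*$.

If $\varepsilon<\delta$, then $\varepsilon^{t'}=\varepsilon\in w$ and $\varepsilon\ahead_\eta\varepsilon$. So the minimum is $0$.

Suppose $\varepsilon>\delta$. By (3), $\varepsilon^t(i)=\varepsilon^{t'}(i)$ for $i<l_\varepsilon$, whereas $\varepsilon^{t'}(i)>\eta\geq\varepsilon^t$ for $i\geq l_\varepsilon$. It follows that $\varepsilon^t\ahead\varepsilon^{t'}$, $\osc(\varepsilon^t,\varepsilon^{t'})=0$, and $k(\varepsilon^{t'},\eta)\leq l_\varepsilon$. By (2) we have $\varepsilon^t\ahead_\eta\varepsilon^{t'}$, and the minimum is again $0$.

Finally, consider $\varepsilon=\delta$. We have
\begin{itemize}
\item $\delta^t(i)=\delta^{t'}(i)$ for $i<k_0$,
\item $\delta^t(i)<\delta^{t'}(i)$ for $k_0\leq i<k_p$, and
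\item $\delta^t\leq\eta<\delta^{t'}(i)$ for $i\geq k_p$.
\end{itemize}
So $\delta^t\ahead\delta^{t'}$. By the way the blocks alternate, $\delta^t(i)<\delta^{t'}(i)<\delta^t(i+1)$ holds exactly when $i=k_j-1$ for some $j$ with $1\leq j\leq p$. Hence $\osc(\delta^t,\delta^{t'})=p$. Moreover, $k(\delta^{t'},\eta)=k_p$ and $k_0\leq k_p\leq K$. By (2) and the choice of $k_0$, it follows that $\delta^t$ is the one and only $\gamma\in w$ such that $\gamma\ahead_\eta\delta^{t'}$. The minimum is therefore $p$, and $\{v,w\}$ is an edge.
\end{proof}

\subsection{Stationary sets}

\begin{lemma}\label{H-edge}
Let $h:\Lambda\to\omega$ and $X\subseteq\Lambda$, and suppose $X_n=\{\delta\in X\,:\,h(\delta)=n\}$ is stationary for infinitely many $n$. Then $X$ contains an edge of $\mathcal H_h$.
\end{lemma}

\begin{proof}
Fix a continuous $\in$-chain $(N_\xi)_{\xi<\omega_1}$ of countable elementary submodels of $H(\omega_2)$ containing $X$, $h$ and the sequence of ladders. Let $E$ be the club $\{N_\xi\cap\omega_1\,:\,\xi\in\Lambda\}$. By a \emph{cut} of $\delta\in E$ we mean a positive integer of the form $|\{i\,:\,\delta\la i\ra\in N_\xi\}|$, where $N_\xi\cap\omega_1<\delta$. Every $\delta\in E$ has infinitely many cuts.

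Take $n$ with $X_n$ stationary, $\delta^*\in X_n\cap E$, and a cut $k_0$ of $\delta^*$. Next take $m>n$, $k_0$ with $X_m$ stationary, and $\gamma^*\in X_m\cap E$. Let $p=m-1$, and choose
$$k_0<l_0<k_1<l_1<\ldots<k_p<l_p$$
so that each $k_j$ is a cut of $\delta^*$ and each $l_j$ is a cut of $\gamma^*$. For $1\leq j\leq p$ let
$$b_j(\gamma)=\{\gamma\la i\ra\,:\,l_{j-1}\leq i<l_j\}\quad\text{and}\quad c_j(\delta)=\{\delta\la i\ra\,:\,k_{j-1}\leq i<k_j\}.$$
Let also $b_{p+1}(\gamma)=\{\gamma\la l_p\ra\}$ and $c_{p+1}(\delta)=\{\delta\la k_p\ra\}$.

By Lemma \ref{spread}, the tuples $(b_j(\gamma))_j$ for $\gamma\in X_m$ form a spread set. So do the tuples $(c_j(\delta))_j$ for those $\delta\in X_n$ with $\delta\la0\ra=\delta^*\la0\ra$. Alternating as before, we find $\gamma\in X_m$ and $\delta\in X_n$ such that
\begin{align*}
\{\delta\la0\ra\}<b_1(\gamma)<c_1(\delta)<\ldots&<b_p(\gamma)<c_p(\delta)\\
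&<b_{p+1}(\gamma)<\{\gamma\}<c_{p+1}(\delta).
\end{align*}
In particular $\gamma<\delta$ and $h(\gamma)>h(\delta)$.

Let $\varphi(i)=|\{j\leq p\,:\,k_j\leq i\}|$ and $\psi(i)=|\{j\leq p\,:\,l_j\leq i\}|$, so that $\psi(i)\leq\varphi(i)\leq p+1$. For all $i\geq k_0$ and all $i'$ we have
\begin{equation}\label{compare}
\delta\la i\ra<\gamma\la i'\ra\quad\text{if and only if}\quad\varphi(i)<\psi(i').
\end{equation}
This gives $\gamma\la i\ra\leq\delta\la i\ra$ for $i\geq k_0$. The same holds for $i<k_0$, since then $\gamma\la i\ra=0$.

Next, $\delta\la i\ra<\gamma\la i'\ra$ always implies $\varphi(i)<\varphi(i')$. For $i\geq k_0$ this follows from (\ref{compare}). For $i<k_0$ we have $\varphi(i)=0$, and $i'\geq m>k_0$ because $\gamma\la i'\ra>0$. Hence $\len(\gamma,\delta)\leq p+1$. The sequence $0,l_0,\ldots,l_p$ attains this bound, as $\varphi(l_j)=\psi(l_j)=j+1$. Thus $\len(\gamma,\delta)=m=h(\gamma)$, and $\{\gamma,\delta\}$ is an edge.
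\end{proof}

\subsection{Ultrafilters}

The following dichotomy is essentially due to Kanamori \cite{Kanamori}. We include its short proof.

\begin{lemma}\label{dichotomy}
Let $U$ be a uniform ultrafilter on $\omega_1$. Either $U$ is $(\omega,\omega_1)$-regular, or there is some $f:\omega_1\to\omega_1$ such that $f_*U$ contains every club.
\end{lemma}

\begin{proof}
Suppose there is no such $f$. We define a decreasing sequence $(E_\alpha)_{\alpha<\omega_1}$ of clubs, starting with $E_0=\omega_1$ and taking intersections at limit stages. Given $E_\alpha$, let $f_\alpha(\xi)=\sup(E_\alpha\cap(\xi+1))$, and let $E_{\alpha+1}\subseteq E_\alpha$ be a club which is not in $(f_\alpha)_*U$.

For $U$-almost all $\xi$ we have $f_\alpha(\xi)\notin E_{\alpha+1}$ and, by uniformity, $f_{\alpha+1}(\xi)\in E_{\alpha+1}$. Therefore
$$A_\alpha=\{\xi\,:\,f_{\alpha+1}(\xi)<f_\alpha(\xi)\}\in U.$$
For each $\xi$, the sequence $(f_\alpha(\xi))_{\alpha<\omega_1}$ is non-increasing, so $\xi\in A_\alpha$ for only finitely many $\alpha$.
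\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{dichotomy}, Corollary \ref{regular} and Fact \ref{image}, it suffices to consider an ultrafilter $U$ on $\omega_1$ containing every club. Since $\omega_1$ is not measurable, there is some $h:\Lambda\to\omega$ which is not constant on any set in $U$.

Let $X\in U$ be a subset of $\Lambda$. For each $n$, the set $\{\delta\in X\,:\,h(\delta)\geq n\}$ is in $U$ and hence stationary. It follows that infinitely many fibres of $h\restriction X$ are stationary. By Lemmas \ref{H-free} and \ref{H-edge}, $\mathcal H_h$ witnesses that $U$ is not $3$-arrow.
\end{proof}

\section{On replacing cofinality by order type}\label{types}

The proof of Lemma \ref{G-edge} used a member of $X$ containing the height of a given model, together with a larger member including it. A set which is merely of large order type need not have such members. In this section we prove Theorem \ref{ordinal}, which shows that the difference is essential.

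Assume $\PFA$, and let $\Omega=\omega_1^\omega$. For $1\leq d<\omega$, let $\mathcal I_d$ be the collection of subsets of $\Omega$ of order type less than $\omega_1^d$. By induction on $d$, whenever $\omega_1^d$ is split into countably many pieces, one of them has type $\omega_1^d$. Hence $\mathcal I_d$ is a $\sigma$-ideal. We call a set \emph{$d$-big} if it is not in $\mathcal I_d$. We call it \emph{large} if it is $d$-big for all $d$, that is, if it has type $\Omega$.

Towards a contradiction, we fix a triangle-free graph $G$ on $\Omega$ with no large independent set. Let $G(v)$ be the set of neighbours of $v$. This set is independent, and so it is not large.

\subsection{Common neighbours}

The first lemma is proved by Todor\v{c}evi\'c's method of forcing an independent set with models as side conditions (see \cite{Forcing} and \cite{PPT}).

\begin{lemma}\label{centred}
Let $Z\subseteq\Omega$ be large and let $d\geq1$. There is a $d$-big $S\subseteq Z$ such that $Z\cap\bigcap_{u\in a}G(u)$ is $d$-big for every finite $a\subseteq S$.
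\end{lemma}

\begin{proof}
We may assume $Z=\Omega$. We identify $\Omega$ with the set of nonempty finite sequences of countable ordinals, ordered by length and then lexicographically. Given an ultrafilter $U$ on $\Omega$, let
$$K(U)=\{u\in\Omega\,:\,G(u)\in U\}.$$
If $U\cap\mathcal I_d=\emptyset$ and $K(U)$ is $d$-big, then $S=K(U)$ works. So let us suppose that
\begin{equation}\label{small}
K(U)\in\mathcal I_d\quad\text{whenever }U\cap\mathcal I_d=\emptyset.
\end{equation}
We will produce a large independent set.

Fix a uniform ultrafilter $W$ on $\omega_1$. A \emph{node} is a pair $x=(n,s)$, where $d\leq n<\omega$ and $s$ is a sequence of countable ordinals of length at most $n-d$. Let $U_x$ be the ultrafilter on $\Omega$ consisting of those $A$ such that
$$(\forall^W\xi_1)\ldots(\forall^W\xi_{n-|s|})\ \ s^\frown(\xi_1,\ldots,\xi_{n-|s|})\in A,$$
where $\forall^W$ means `for $W$-almost all'. Every member of $U_x$ is $(n-|s|)$-big, so $K(U_x)\in\mathcal I_d$ by (\ref{small}). If $x$ is a vertex rather than a node, we let $U_x$ be the principal ultrafilter at $x$, so that $K(U_x)=G(x)$.

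Let $\mathcal P$ consist of the triples $p=(F_p,E_p,\mathcal N_p)$ with the following properties.
\begin{enumerate}
\item $F_p$ is a finite set of vertices and $E_p$ is a finite set of nodes.
\item $F_p\cap K(U_x)=\emptyset$ for all $x\in F_p\cup E_p$.
\item $\mathcal N_p$ is a finite $\in$-chain of countable elementary submodels of $H(\omega_2)$.
\item If $N\in\mathcal N_p$ and $v\in F_p\setminus N$, then $v\notin\bigcup(\mathcal I_d\cap N)$.
\item Given two members of $F_p$, some $N\in\mathcal N_p$ contains exactly one of them.
\end{enumerate}
We order $\mathcal P$ by reverse inclusion in each coordinate.

\begin{claim}
$\mathcal P$ is proper.
\end{claim}

\begin{proof}
Let $M$ be a countable elementary submodel of a large $H(\theta)$ containing $G$, $W$ and $\mathcal P$, and let $N=M\cap H(\omega_2)$. We can add $N$ to any condition in $M$. So suppose $N\in\mathcal N_p$ and $p\in D$, where $D\in M$ is dense. We must find a condition in $D\cap M$ compatible with $p$.

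Let $x_1,\ldots,x_l$ list $(F_p\cup E_p)\setminus N$. We first show that every $d$-big $Y\in N$ has a member in $N$ lying outside $\bigcup_iK(U_{x_i})$. Suppose not. Each $U_{x_i}$ is disjoint from $\mathcal I_d\cap N$; for vertices this is clause (4). By elementarity of $M$, for every finite $a\subseteq Y$ and every $A\in\mathcal I_d$ there is then a tuple $(y_1,\ldots,y_l)$ of vertices and nodes such that $a\subseteq\bigcup_iK(U_{y_i})$ and $A\notin U_{y_i}$ for all $i$. Let $R_{a,A}$ be the set of these tuples. The sets $R_{a,A}$ have the finite intersection property, so they lie in some ultrafilter $\mathcal W$. Let
$$U_i=\{B\subseteq\Omega\,:\,\{\vec y\,:\,B\in U_{y_i}\}\in\mathcal W\}.$$
Each $U_i$ is an ultrafilter disjoint from $\mathcal I_d$, and $Y\subseteq\bigcup_iK(U_i)$. This contradicts (\ref{small}).

Now let $r=(F_p\cap N,E_p\cap N,\mathcal N_p\cap N)$, which is a condition in $M$. List $F_p\setminus N$ as $v_1,\ldots,v_k$, in the order induced by the chain $\mathcal N_p$. Let $T_k$ be the set of tuples $(u_1,\ldots,u_k)$ such that $F_q=F_r\cup\{u_1,\ldots,u_k\}$ for some $q\in D$ extending $r$. For $j<k$, let $T_j$ be the set of $j$-tuples $\vec u$ such that $\{u\,:\,\vec u^{\,\frown}(u)\in T_{j+1}\}$ is $d$-big. All these sets are in $N$.

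By downward induction, $(v_1,\ldots,v_j)\in T_j$ for all $j\leq k$. Indeed, for $j<k$ there is some $N'\in\mathcal N_p$ which includes $N$ and contains $v_1,\ldots,v_j$ but not $v_{j+1}$. The set of $u$ with $(v_1,\ldots,v_j,u)\in T_{j+1}$ is in $N'$ and contains $v_{j+1}$, so it is $d$-big by (4).

Hence the empty tuple is in $T_0$. Using the second paragraph $k$ times, we find $(u_1,\ldots,u_k)\in T_k\cap N$ with no $u_j$ in $\bigcup_iK(U_{x_i})$. Let $q\in D\cap M$ witness that this tuple is in $T_k$. We check that the coordinatewise union of $p$ and $q$ is a condition. Clauses (3)--(5) hold because $q\in N$ and $q$ extends $r$. As for (2), the set $F_q$ avoids each $K(U_{x_i})$; in particular there are no edges between $F_q$ and $F_p\setminus N$. And if $x\in E_q$, then $K(U_x)\in\mathcal I_d\cap N$, so $F_p\setminus N$ avoids $K(U_x)$ by (4).
\end{proof}

Let $p\in\mathcal P$ and $A=\bigcup_{u\in F_p}G(u)$. For a node $x$, the requirement in (2) says exactly that $A\notin U_x$. This allows us to extend $p$ in three ways.
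\begin{itemize}
\item As $A$ is not large, we may add $(n,\emptyset)$ to $E_p$ for every high enough $n$.
\item If $(n,s)\in E_p$ and $|s|<n-d$, we may add $(n,s^\frown(\xi))$ to $E_p$ for $W$-almost every $\xi$.
\item If $(n,s)\in E_p$ and $|s|=n-d$, we may add to $F_p$ a vertex of length $n$ extending $s$.
\end{itemize}
For the last point, first add a model $N$ containing $p$ and the sets $K(U_x)$ for $x\in E_p$. The vertices of length $n$ which extend $s$ and lie outside $A$ form a $d$-big set, and any one of them outside $\bigcup(\mathcal I_d\cap N)$ will do.

By $\PFA$, applied to $\aleph_1$ dense sets, there is a filter on $\mathcal P$ whose sets $F$ of vertices and $E$ of nodes are as follows. There are infinitely many $n$ with $(n,\emptyset)\in E$; every $(n,s)\in E$ with $|s|<n-d$ has uncountably many immediate successors in $E$; and for every $(n,s)\in E$ with $|s|=n-d$, some member of $F$ of length $n$ extends $s$. Then $F$ is independent, and it has type at least $\omega_1^{n-d}$ for infinitely many $n$. This contradicts the choice of $G$.
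\end{proof}

\subsection{The independent set}

From now on we only use Lemma \ref{centred} and two standard consequences of $\MA_{\aleph_1}$: any $\aleph_1$ functions from $\omega$ to $\omega$ are eventually dominated by a single function, and no family of $\aleph_1$ subsets of $\omega$ is splitting. We write $\subseteq^*$ for inclusion modulo finite sets.

\begin{lemma}\label{step}
Let $Z\subseteq\Omega$ be large and let $d\geq1$. There are an independent $d$-big $X\subseteq Z$ and a large $Z'\subseteq Z$ with no edges between $X$ and $Z'$.
\end{lemma}

\begin{proof}
For each $m\geq1$, let $S_m\subseteq Z$ be given by Lemma \ref{centred} for $m$. We may assume it has type exactly $\omega_1^m$. Any two members of $S_m$ have a common neighbour, so $S_m$ is independent. Since $\mathcal I_{2d}$ is a $\sigma$-ideal, there are $e\geq1$ and $X_0\subseteq S_{2d}$ of type $\omega_1^{2d}$ such that $G(v)\in\mathcal I_e$ for all $v\in X_0$. We will find $X$ inside $X_0$.

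Write $\Omega$ as an increasing union of countably infinite sets $\Omega_\alpha$, for $\alpha<\omega_1$. For $v\in X_0$ and $\alpha<\omega_1$, let
$$B(v,\alpha)=\{m\,:\,G(v)\cap S_m\cap\Omega_\alpha\neq\emptyset\}.$$
Fix an infinite set $B$ of integers above $e$ such that, for all $v$ and $\alpha$, either $B\subseteq^*B(v,\alpha)$ or $B\cap B(v,\alpha)$ is finite. Let
$$Q_\alpha=\{v\in X_0\,:\,B\subseteq^*B(v,\alpha)\}.$$

Suppose first that some $Q_\alpha$ is $d$-big, and enumerate $\Omega_\alpha$ as $(u_i)_{i<\omega}$. For $v\in Q_\alpha$, let $g_v(m)$ be the least $i$ with $u_i\in G(v)\cap S_m$, or $0$ if there is none. Let $g$ eventually dominate each $g_v$, and let $a_m=S_m\cap\{u_i\,:\,i\leq g(m)\}$. As $\mathcal I_d$ is a $\sigma$-ideal, there are a $d$-big $X\subseteq Q_\alpha$ and some $m_0$ such that every $v\in X$ has a neighbour in $a_m$ for every $m\in B\setminus m_0$. The set
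$$Y_m=Z\cap\bigcap_{u\in a_m}G(u)$$
is $m$-big. For $m\in B\setminus m_0$, any $v\in X$ and $w\in Y_m$ have a common neighbour, and so they are not joined. We may therefore take $Z'=\bigcup_{m\in B\setminus m_0}Y_m$.

Suppose now that $Q_\alpha\in\mathcal I_d$ for all $\alpha$. Divide $X_0$ into $\omega_1^d$ consecutive intervals of type $\omega_1^d$. For each $m\in B$, divide $S_m$ into $\omega_1^{m-e}$ consecutive intervals of type $\omega_1^e$. We pick one point from each of these intervals, in a recursion of length $\omega_1$, as follows.
\begin{itemize}
\item In an interval of $X_0$, we pick a point outside $Q_\alpha$, where $\alpha$ is such that $\Omega_\alpha$ contains all points picked so far.
\item In an interval of some $S_m$, we pick a point outside $G(v)$ for every $v$ picked so far from an interval of $X_0$. This is possible because $\mathcal I_e$ is a $\sigma$-ideal.
\end{itemize}
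Let $X_1$ and $Y_m$ be the sets of points picked from the intervals of $X_0$ and of $S_m$, respectively. They have types $\omega_1^d$ and $\omega_1^{m-e}$.

Let $v\in X_1$, and let $\alpha$ be the ordinal used when $v$ was picked. A neighbour of $v$ in $Y_m$ must have been picked before $v$, and then $m$ lies in the finite set $B\cap B(v,\alpha)$. So $v$ has neighbours in only finitely many $Y_m$. Hence there are a $d$-big $X\subseteq X_1$ and some $m_0$ such that no edge joins $X$ to the large set $Z'=\bigcup_{m\in B\setminus m_0}Y_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ordinal}]
Let $Z_0=\Omega$. Given $Z_{d-1}$, use Lemma \ref{step} to find an independent $d$-big $X_d\subseteq Z_{d-1}$ and a large $Z_d\subseteq Z_{d-1}$ with no edges between them. Then $\bigcup_{d\geq1}X_d$ is large and independent, contrary to the choice of $G$.
\end{proof}

The first case in the proof of Lemma \ref{step} relies on the fact that vertices with a common neighbour are not joined, and so the argument is specific to triangles. We do not know whether $\omega_1^\omega\to(\omega_1^\omega,4)^2$ is consistent, nor whether $\MA_{\aleph_1}$ suffices for Theorem \ref{ordinal}.

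\begin{thebibliography}{99}

\bibitem{Baumgartner} J.~E. Baumgartner, \emph{Remarks on partition ordinals}, in: Set Theory and its Applications, Lecture Notes in Math. 1401, Springer, 1989, 5--17.

\bibitem{BT} J.~E. Baumgartner and A.~D. Taylor, \emph{Partition theorems and ultrafilters}, Trans. Amer. Math. Soc. 241 (1978), 283--309.

\bibitem{BMS} T. Benhamou, J.~T. Moore and L. Serafin, \emph{Ultrafilters over successor cardinals and the Tukey order}, preprint, 2025.

\bibitem{Chang} C.~C. Chang, \emph{A partition theorem for the complete graph on $\omega^\omega$}, J. Combin. Theory Ser. A 12 (1972), 396--452.

\bibitem{CGW} W. Chen, S. Garti and T. Weinert, \emph{Cardinal characteristics of the continuum and partitions}, Israel J. Math. 235 (2020), 13--38.

\bibitem{Donder} H.-D. Donder, \emph{Regularity of ultrafilters and the core model}, Israel J. Math. 63 (1988), 289--322.

\bibitem{EH} P. Erd\H{o}s and A. Hajnal, \emph{Ordinary partition relations for ordinal numbers}, Period. Math. Hungar. 1 (1971), 171--185.

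\bibitem{Hajnal} A. Hajnal, \emph{A negative partition relation}, Proc. Nat. Acad. Sci. U.S.A. 68 (1971), 142--144.

\bibitem{Jech} T. Jech, \emph{Set Theory}, third edition, Springer, 2003.

\bibitem{JS} T. Jech and S. Shelah, \emph{A partition theorem for pairs of finite sets}, J. Amer. Math. Soc. 4 (1991), 647--656.

\bibitem{Kanamori} A. Kanamori, \emph{Weakly normal filters and irregular ultrafilters}, Trans. Amer. Math. Soc. 220 (1976), 393--399.

\bibitem{KT} A. Kanamori and A.~D. Taylor, \emph{Negative partition relations for ultrafilters on uncountable cardinals}, Proc. Amer. Math. Soc. 92 (1984), 83--89.

\bibitem{Larson} J.~A. Larson, \emph{An ordinal partition from a scale}, in: Set Theory (C.~A. Di Prisco et al., eds.), Kluwer, 1998, 109--125.

\bibitem{Forcing} S. Todor\v{c}evi\'c, \emph{Forcing positive partition relations}, Trans. Amer. Math. Soc. 280 (1983), 703--720.

\bibitem{PPT} S. Todor\v{c}evi\'c, \emph{Partition Problems in Topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

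\end{thebibliography}

\end{document}
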